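\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\newcommand{\K}{{\bf K}}
\newcommand{\G}{{\bf G}}
\newcommand{\bL}{{\bf L}}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\w}{{\bf w}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}~}
\newcommand{\pf}[1]{\bigskip\noindent{\sl #1}~}

\begin{document}
\title{Moving Targets of Arbitrary Height and Sharp Lower Bounds for Resultants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $F\in{\bf Z}[X_0,\dots,X_m]$ be a product of $q$ linear forms with algebraic coefficients, any $m+1$ of which are linearly independent, and consider the inequality
\[ 0<|F(\x)|<|\x|^{\nu}\quad\text{in }\x\in{\bf Z}^{m+1}. \]
Gy\H ory and Ru [GyR] proved that it has finitely many solutions if $\nu<q-2m$. They also allowed $F$ to run through a sequence $F_n$ with a common splitting field, as long as the solutions $\x_n$ satisfy
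\begin{equation}
h(F_n)=o(h(\x_n)),
\end{equation}
and they applied this to resultants. Condition (1.1) is inherited from the theorems with moving targets of Vojta [V 2] and Ru and Vojta [RV].

Much less is known when the two heights are comparable. Let $P,Q\in{\bf Z}[X,Y]$ be binary forms of degrees $r\ge s\ge3$ such that $PQ$ has no multiple factor. Evertse and Gy\H ory [EGy] showed that
\begin{equation}
|\Res(P,Q)|\gg\big(|D(P)|^{s/(r-1)}|D(Q)|^{r/(s-1)}\big)^{\kappa}
\end{equation}
for every $\kappa<1/17$, where $D$ denotes the discriminant. Writing $P_U(\x)=P(U\x)$, Evertse [E 1], [E 3] showed that each of the estimates
\begin{equation}
H(P_U)\ll|D(P)|^{21/(r-1)},\qquad
|\Res(P,Q)|\gg\big(H(P_U)^sH(Q_U)^r\big)^{1/718}
\end{equation}
holds for some $U\in GL_2({\bf Z})$. The implied constants are ineffective and depend on the degrees and the splitting field. To our knowledge, these exponents have not been improved.

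In this paper we prove approximation theorems in which the heights of the moving targets are unrestricted. First, the inequality of the subspace theorem holds uniformly in the linear forms, with a loss of only $\epsilon$ times their height, outside a number of subspaces which depends neither on the number field nor on the set of places (cf. Theorem 1). Secondly, on the projective line we prove an inequality with no exceptions at all. It determines, up to an absolute factor, how well $r$ points can approximate $s$ others on average (cf. Theorem 2).

As consequences we obtain a lower bound for decomposable forms without condition (1.1) (cf. Theorem 3), and we find the true exponents in (1.2) and (1.3) for large degrees. The supremum $\kappa(r,s)$ of the exponents for which (1.2) holds for all splitting fields satisfies
\[ \frac12-\kappa(r,s)\asymp\frac{\log(2er)}{s\log(er/s)}\qquad\text{for all }r\ge s\ge3, \]
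with absolute constants (cf. Theorem 4). In particular $\frac12-\kappa(r,r)\asymp(\log r)/r$. For large degrees, the numbers $21$ and $1/718$ in (1.3) can be replaced by $2+\epsilon$ and $1/4-\epsilon$, and both $2$ and $1/4$ are best possible (cf. Theorem 5). As in the earlier work, our constants depend ineffectively on the field. For small degrees we do not improve the earlier exponents.

Proofs of Vojta's conjectures were announced in December 2026 (see the account in [X]). We make no use of them. Applied to the space of all configurations of points and targets, those conjectures give inequalities outside an unspecified closed subset, in which the coefficient of the height of the targets is not small. Theorems 2, 4 and 5 have no exceptional subset, and the logarithm above is forced by very special configurations.

\section{Notation and statement of the main results}

Let $\K$ be a number field. For a place $v$ of $\K$, let $|\ |_v$ extend the usual or a $p$-adic absolute value of ${\bf Q}$, let $d_v$ be the local degree, and put $n_v=d_v/[\K:{\bf Q}]$. For a vector or a polynomial, $|\ |_v$ is the maximum over the coefficients, and $h(\x)=\sum_vn_v\log|\x|_v$. Let $S$ be a finite set of places containing the archimedean ones, and $O_S$ the ring of $S$-integers. Put $N_S(a)=\prod_{v\in S}|a|_v^{d_v}$ and $H_S(\x)=\prod_{v\in S}|\x|_v^{d_v}$.

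For a system $\bL=(L_1,\dots,L_q)$ of non-zero linear forms in $\K[X_0,\dots,X_m]$, put $h(\bL)=\max_jh(L_j)$ and
\[ \lambda_v(\bL,\x)=\max_J\log^+\frac{|\det(L_j)_{j\in J}|_v\,|\x|_v^{m+1}}{\prod_{j\in J}|L_j(\x)|_v}, \]
where $J$ runs through the subsets of $\{1,\dots,q\}$ with $m+1$ elements.

\head{Theorem 1.}{\sl Let $q>m\ge1$ and $0<\epsilon\le1$. There are constants $c=c(m,\epsilon)$ and $C=C(\K,S,m,q,\epsilon)$ such that, for every system $\bL$, the inequality
\begin{equation}
\sum_{v\in S}n_v\lambda_v(\bL,\x)\le(m+1+\epsilon)h(\x)+\epsilon h(\bL)+C
\end{equation}
holds for all $\x\in\K^{m+1}$ outside a union of at most $(2q)^c$ proper subspaces.}

\head{Remark 1.}The subspaces depend on $\bL$, but $C$ does not. For a fixed system, with $C$ allowed to depend on it, the independence of the exceptional subspaces from $\K$ and $S$ is due to Vojta [V 1]; see also Schmidt [Sch 2]. The quantitative subspace theorems [E 2], [EF] are uniform in $\bL$ and explicit, but for an inequality such as (2.1) their number of subspaces is exponential in $|S|$.

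\head{Remark 2.}Suppose that $\K$ is Galois over a field $\K_0$ containing the coefficients of $\bL$, and that $S$ is Galois stable. If $\x$ violates (2.1), then so do its conjugates. Hence (2.1) holds for every point whose conjugates cannot be covered by $(2q)^c$ proper subspaces, whatever its height. This conclusion requires a bound which does not grow with $\K$ and $S$.

\bigskip
For distinct $a,b\in{\bf P}^1(\K)$ put $\lambda_v(a,b)=\log(|a|_v|b|_v/|\det(a,b)|_v)$. Then
\begin{equation}
\sum_vn_v\lambda_v(a,b)=h(a)+h(b).
\end{equation}
The inequalities $\lambda_v(a,b)\ge0$ and $\lambda_v(a,c)\ge\min(\lambda_v(a,b),\lambda_v(b,c))$ hold for finite $v$, and hold up to $\log2$ for infinite $v$. For disjoint sets $A,B\subset{\bf P}^1(\K)$ with $|A|=r\ge|B|=s\ge1$, let $h(A),h(B)$ be the mean heights of their points, and put
\[ \Lambda_S(A,B)=\frac1r\sum_{a\in A}\sum_{v\in S}n_v\max_{b\in B}\lambda_v(a,b),\qquad
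\omega(r,s)=\frac{\log(2er)}{\log(er/s)}. \]
Note that $1\le\omega(r,s)\le1+\log(2s)$.

\head{Theorem 2.}{\sl {\rm(i)} There is a constant $C=C(\K,S,r,s)$ such that, for all $A,B$ as above,
\[ \Lambda_S(A,B)\le4\,\omega(r,s)\,(h(A)+h(B))+C. \]
{\rm(ii)} Let $\epsilon>0$. If $r$ exceeds a bound depending only on $s$ and $\epsilon$, then
\[ \Lambda_S(A,B)\le(2+\epsilon)h(A)+\epsilon h(B)+C(\K,S,r,s,\epsilon). \]}

\head{Remark 3.}Liouville's inequality (2.2) gives (i) with the factor $s$. We show in Section 6 that $4\,\omega(r,s)$ cannot be replaced by a number smaller than $(\omega(r,s)-3)/8$.

\section{Proof of Theorem 1}

We use three known results. Let $\Phi\ne0$ be a polynomial in $k$ blocks of $D$ variables over $\bar{\bf Q}$, homogeneous of degree $d_l\ge1$ in the $l$-th block, and let $\E_l$ be a hyperplane in that block. Choose coordinates in which $\E_l$ is given by $T_l=0$. The {\sl index} of $\Phi$ along $(\E_1,\dots,\E_k)$ is the least value of $\iota(\sigma)=\sum_l\sigma_l/d_l$ over the monomials of $\Phi$, where $\sigma_l$ is the exponent of $T_l$. For $D=2$ this is the index at a point of $({\bf P}^1)^k$. Let $\Vol(t)$ be the volume of $\{x\in[0,1]^k:\sum x_l\le t\}$.

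\head{Theorem A}(Dyson's lemma, [EV, Theorem 0.4]). {\sl Let $D=2$ and $d_1\ge\dots\ge d_k$. Let $z_1,\dots,z_n\in({\bf P}^1)^k$, $n\ge2$, have distinct $l$-th coordinates for each $l$. If $\Phi$ has index at least $t_i$ at $z_i$ for each $i$, then}
\[ \sum_i\Vol(t_i)\le\prod_l\Big(1+(n-2)\sum_{j>l}d_j/d_l\Big). \]

\head{Theorem B}(Roth's lemma for hyperplanes, [BG, Lemma 7.5.19]). {\sl There is a $\vartheta=\vartheta(D,k)>0$ such that, if $d_{l+1}\le\vartheta d_l$ for $l<k$ and $h(\Phi)+d_1\le\vartheta\min_ld_lh(\E_l)$, then the index of $\Phi$ along $(\E_1,\dots,\E_k)$ is less than $1$. Here $h(\E_l)$ is the height of a linear form defining $\E_l$.}

\head{Theorem C}(Minkowski's theorem and Siegel's lemma, [BV]). {\sl {\rm(i)} For $v\in S$, let $M_{v,0},\dots,M_{v,m}$ be linear forms over $\K_v$ of determinant $\pm1$, and let $c_{v,a}$ be real numbers. Let ${\mathcal C}(\mu)$ be the set of $\y\in O_S^{m+1}$ such that $|M_{v,a}(\y)|_v$ is at most $e^{-c_{v,a}}$ for finite $v\in S$, and at most $e^{\mu-c_{v,a}}$ for infinite $v$. Let $\mu_a$ be the least $\mu$ for which ${\mathcal C}(\mu)$ contains $a+1$ independent vectors. Then $\sum_a\mu_a=\sum_{v,a}n_vc_{v,a}+O_{\K,S,m}(1)$.

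{\rm(ii)} Any $M\le N/2$ homogeneous linear equations in $N$ unknowns over $\K$, each of height at most $h$, have a non-zero solution of height at most $(2M/N)(h+\log N)+O_{\K}(1)$.}

\bigskip
Lemmas 1 and 2 follow Schmidt's method [Sch 1], with Evertse's form of Davenport's lemma [E 2]. The additional observation is that the auxiliary polynomial has small height even when the targets do not, and that one polynomial serves all solutions and all places. Dyson's lemma then counts the exceptions.

In this section $c_0,c_1,\dots$ depend only on $m$, while implied constants may depend on $\K,S,m,q,\epsilon$. Put $b(\bL)=1+h(\bL)$ and $\gamma=\epsilon/(4m(m+1))$.

A {\sl label} is a sequence $j_0,\dots,j_m$ in $\{1,\dots,q\}$ together with an ordering of the variables. Given a label, divide $L_{j_0}$ by the coefficient of the first variable, use the resulting form to eliminate that variable from $L_{j_1},\dots,L_{j_m}$, and continue. If no pivot vanishes, we obtain forms $M_0,\dots,M_m$ of determinant $\pm1$. If a pivot vanishes, and also for one extra label, we put $M_a=X_a$. The number of labels is $q'=(m+1)!\,q^{m+1}+1$. A label is {\sl $v$-admissible} if $|M_a|_v\le1$ for all $a$.

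For $1\le p\le m$ let $W=\bigwedge^{m+1-p}\K^{m+1}$ and $D=\dim W$. Each label gives coordinates $M_\alpha=\bigwedge_{a\in\alpha}M_a$ on $W$, where $|\alpha|=m+1-p$. Their matrix has determinant $\pm1$. Its entries and those of its inverse have height at most $c_1b(\bL)$.

We call a hyperplane $\E\subset W$ {\sl exceptional of size} $H$, where $H\ge b(\bL)$, if the following holds. For each $v\in S$ there are a $v$-admissible label, with coordinates $M_{v,\alpha}$, and real numbers $e_{v,\alpha}$, such that
\begin{equation}
\sum_{v,\alpha}n_ve_{v,\alpha}\le-\gamma,\qquad\sum_{v,\alpha}n_v|e_{v,\alpha}|\le c_0,
\end{equation}
and such that $\E$ has a basis of $S$-integral vectors $\w$ satisfying
\begin{equation}
|M_{v,\alpha}(\w)|_v\le\exp(He_{v,\alpha})\quad\text{for all $v\in S$ and all $\alpha$}.
\end{equation}

\head{Lemma 1.}{\sl Let $c_0$ and $C$ be large enough. Suppose that $\x$ violates (2.1) and that no $L_j(\x)$ vanishes. Then $\x$ lies in a subspace $V$ of some dimension $p$, $1\le p\le m$, such that $\{\w\in W:\w\wedge\bigwedge^pV=0\}$ is exceptional of size $H=h(\x)+b(\bL)$. Moreover $H\ge C/q-O(1)$.}

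\pf{Proof.}By the product formula the left side of (2.1) is at most $qH+O(1)$. This gives the last assertion, so $H$ is large.

For each $v\in S$ there is a $v$-admissible label with
\[ \prod_a|M_{v,a}(\x)|_v\ll|\x|_v^{m+1}e^{-\lambda_v(\bL,\x)}. \]
If $\lambda_v(\bL,\x)=0$, take the extra label. Otherwise start from a maximizing set $J$. At each step of the elimination choose, among the remaining forms, one with least $|L(\x)|_v/|L|_v$, and use its largest coefficient as pivot. The values of the other forms at $\x$ are then at most doubled. Since the product of the pivots is $\pm\det(L_j)_{j\in J}$, the estimate follows. We can therefore choose $c_{v,a}\ge0$ with
\[ |M_{v,a}(\x)|_v\ll|\x|_ve^{-c_{v,a}},\qquad\sum_{v,a}n_vc_{v,a}=(m+1)h(\x)+\epsilon H. \]

Apply Theorem C (i), and take independent vectors $\y_a\in{\mathcal C}(\mu_a)$. We have $\mu_0\ge h(\y_0)-O(1)\ge-O(1)$, so $\sum|\mu_a|\le(m+2)H+O(1)$. A non-zero scalar multiple of $\x$ lies in ${\mathcal C}(\mu^*)$, where $\mu^*=h(\x)+O(1)$. Thus $\mu_0\le\mu^*$, whereas $\mu_m\ge\mu^*+\epsilon H/(m+1)-O(1)$. Hence, for some $p$ with $1\le p\le m$,
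\[ \mu_p\ge\max(\mu_{p-1},\mu^*)+2\gamma H. \]
It follows that $\x$ lies in the span $V$ of $\y_0,\dots,\y_{p-1}$.

For infinite $v$, use the coordinates $e^{c_{v,a}}M_{v,a}$. Select the largest coordinate of $\y_0$, make that coordinate of the later vectors zero by subtracting $\K_v$-multiples of $\y_0$, and continue with $\y_1$. Each step at most doubles the norms. After renumbering the coordinates at $v$, the new vectors satisfy
\begin{equation}
|M_{v,a}(\y_j)|_v\ll\exp(-c_{v,a}+\min(\mu_a,\mu_j))\qquad(0\le a,j\le m).
\end{equation}
This estimate survives the addition of bounded multiples of earlier vectors to later ones. The unipotent triangular matrices over the ring of integers of $\K$ are cocompact in those over $\K\otimes{\bf R}$. So one such integral matrix achieves (3.3) at all infinite places. It changes neither $V$ nor the bounds at the finite places.

Put $\alpha_0=\{p,\dots,m\}$. The vectors $\w_\beta=\bigwedge_{j\in\beta}\y_j$ with $\beta\ne\alpha_0$ form a basis of the hyperplane in the lemma. For finite $v\in S$ we have $\log|M_{v,\alpha}(\w_\beta)|_v\le-\sum_{a\in\alpha}c_{v,a}$. For infinite $v$, (3.3) gives the bound $\sum_{a\in\alpha}(\mu_a-c_{v,a})+O(1)$. When $\alpha=\alpha_0$ we may subtract $2\gamma H$ from it, because $\beta$ contains an index less than $p$. The sum of all these bounds, with weights $n_v$, is $-2\gamma H+O(1)$. Dividing them by $H$ gives the required $e_{v,\alpha}$. \hfill Q.E.D.

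\head{Lemma 2.}{\sl There are $\eta,\gamma'\in(0,1)$ and $c'$ depending only on $m,\epsilon$, an integer $k$ with $1/\gamma'\le k\le c'\log(2q)$, and $H_0=O(1)$, with the following property. Given systems $\bL^{(1)},\dots,\bL^{(k)}$ and positive integers $d_1,\dots,d_k$, there is a polynomial $\Phi\ne0$ on $W^k$ of these degrees such that
\begin{equation}
h(\Phi)\le c_2\eta\sum_ld_l\,b(\bL^{(l)})+O(1),
\end{equation}
and such that $\Phi$ has index at least $\gamma'k$ along $(\E_1,\dots,\E_k)$ whenever

{\rm(a)} $\E_l$ is exceptional for $\bL^{(l)}$, of size $H_l\ge H_0$, with labels independent of $l$;

{\rm(b)} the associated numbers satisfy $\sum_{v,\alpha}n_v|e^{(l)}_{v,\alpha}-e^{(1)}_{v,\alpha}|\le\eta$ for all $l$;

{\rm(c)} for some $R$ we have $R\le d_lH_l\le(1+\eta)R$ for all $l$.}

\pf{Proof.}Let $\eta\le1/2$. Call a monomial with exponents $\nu_{l,\alpha}$ balanced if $|\sum_l\nu_{l,\alpha}/d_l-k/D|\le\eta k$ for all $\alpha$. For a random monomial and a fixed $\alpha$, the $k$ quotients $\nu_{l,\alpha}/d_l$ are independent, lie in $[0,1]$ and have mean $1/D$. By Hoeffding's inequality, the proportion of unbalanced monomials is at most $2De^{-2\eta^2k}$. Choose $k$ with $2Dq'e^{-2\eta^2k}\le\eta$.

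We require that, for every label, only balanced monomials occur when $\Phi$ is written in the corresponding coordinates $M^{(l)}_\alpha$. The number of these linear conditions is at most $\eta$ times the number of unknowns. Each has height at most $c_3\sum d_l\,b(\bL^{(l)})$. So Theorem C (ii) gives (3.4).

Assume (a), (b), (c), and put $|d|=\sum d_l\le2kR/H_0$. Substitute $\sum_\beta u_{l,\beta}\w^{(l)}_\beta+T_l{\bf z}_l$ for the $l$-th block. Here the $\w^{(l)}_\beta$ are the basis in (3.2), and ${\bf z}_l$ is a standard basis vector outside $\E_l$. Let $g\ne0$ be the coefficient of a monomial in which the $T_l$ have exponents $\sigma_l$. For $v\notin S$ we have $|g|_v\le|\Phi|_v$. For $v\in S$, expand $\Phi$ in the coordinates of the label at $v$. That label is admissible, so
\[ \log|g|_v\le\log|\Phi|_v+O(|d|)+\max_\nu\sum_{l,\alpha}\nu_{l,\alpha}H_le^{(l)}_{v,\alpha}+\sum_{l,\alpha}\sigma_lH_l|e^{(l)}_{v,\alpha}|, \]
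where $\nu$ is balanced. Sum over all $v$, and use the product formula, (3.1), (3.4), (b) and (c). We obtain
\[ 0\le-\gamma kR/D+c_4\eta kR+O(kR/H_0)+2c_0R\,\iota(\sigma). \]
If $\eta$ is small in terms of $m,\epsilon$ and $H_0$ is large, then $\iota(\sigma)\ge\gamma'k$ with $\gamma'=\gamma/(2^{m+3}c_0)$. Finally, increase $k$ if necessary so that $\gamma'k\ge1$. \hfill Q.E.D.

\pf{Proof of Theorem 1.}The hyperplane in Lemma 1 determines $V$. We therefore fix $p$ and count exceptional hyperplanes, in two ranges of the size.

{\sl Sizes much larger than $b(\bL)$.} Consider a sequence of systems and exceptional hyperplanes along which $H/b(\bL)\to\infty$. We claim that $h(\E)=o(H)$. Otherwise, on a subsequence, $h(\E)\ge\theta H$ with $\theta>0$ fixed, the labels are constant, and the $e_{v,\alpha}$ converge. Take $k$ late members with all $H_{l+1}/H_l$ large, and put $d_l=\lceil R/H_l\rceil$ with $R$ large. The polynomial of Lemma 2 has index at least $1$, and $h(\Phi)+d_1\le\vartheta\theta R$ by (3.4). This contradicts Theorem B.

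Write a linear form $\varphi$ on $W$ in the coordinates of each label, and call the pattern of its vanishing coefficients its {\sl type}. These coefficients are $q'D$ linear functions of $\varphi$. The set of those that vanish is determined by a maximal independent subset, so there are at most $(q'D+1)^D$ types.

Given an exceptional $\E$, let $\varphi_{v,\alpha}$ be the coefficients of $\varphi$ for the label at $v$, and put
\[ h^*(\varphi)=\sum_{v\in S}n_v\max_\alpha\big(\log|\varphi_{v,\alpha}|_v+He_{v,\alpha}\big)+\sum_{v\notin S}n_v\log|\varphi|_v. \]
This is invariant under scaling of $\varphi$. Making one standard coefficient of $\varphi$ equal to $1$, we see that
\begin{equation}
h^*(\varphi)=H\sum_{v\in S}n_v\max\{e_{v,\alpha}:\varphi_{v,\alpha}\ne0\}+O(h(\varphi)+b(\bL)).
\end{equation}
Now let $\varphi(\w)$ be the determinant of $\w$ and the basis in (3.2). Then $\varphi$ defines $\E$, and $h^*(\varphi)\le-\gamma H+O(1)$. Let $\varphi'$ have the same type, with $h(\varphi')\le h(\varphi)$. Along our sequence, (3.5) gives $h^*(\varphi')\le-\gamma H+o(H)$. By (3.2) and the product formula, $\varphi'$ eventually vanishes on the basis of $\E$, and so defines $\E$.

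Consequently there is a $C_1=O(1)$ such that an exceptional hyperplane of size greater than $C_1b(\bL)$ is the unique hyperplane of least height in its type. There are at most $(q'D+1)^D$ of these.

{\sl Sizes at most $C_1b(\bL)$.} We claim that there are at most $2(\gamma')^{-k}$ exceptional hyperplanes of such sizes once $b(\bL)$ exceeds some $C_2=O(1)$. Otherwise there are an integer $n>2(\gamma')^{-k}$ and a sequence of systems with $b(\bL)\to\infty$, each having $n$ distinct such hyperplanes $\E_i$. On a subsequence, for each $i$, the labels are constant, and the $e_{v,\alpha}$ and the ratio of the size to $b(\bL)$ converge.

Take $k$ late members with rapidly increasing $b(\bL^{(l)})$, and put $d_l=\lceil R_0/b(\bL^{(l)})\rceil$ with $R_0$ large. Conditions (a), (b), (c) hold for every $i$, with $R$ depending on $i$. So a single polynomial $\Phi$ has index at least $\gamma'k$ along each of the $n$ tuples $(\E_i^{(1)},\dots,\E_i^{(k)})$. Restrict $\Phi$ to a product of $k$ general lines in ${\bf P}(W)$. The restriction is non-zero, the indices do not decrease, and each line meets its $n$ hyperplanes in distinct points. Since $\Vol(\gamma'k)\ge(\gamma')^k$, Theorem A gives $n(\gamma')^k\le2$, a contradiction.

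Finally, choose $C$ so large that $H>C_1C_2$ in Lemma 1. Then the second range occurs only if $b(\bL)>C_2$. We add the two counts over $p=1,\dots,m$, and include the $q$ hyperplanes $L_j=0$. Since $k\le c'\log(2q)$, the total is at most $(2q)^{c(m,\epsilon)}$. \hfill Q.E.D.

\section{Proof of Theorem 2}

On the projective line we can treat points and targets alike. Let $Z$ be a standard normal random variable. Define the Gaussian isoperimetric function $I$ on $[0,1]$ by
\[ I(x)={\bf E}(Z\,1_{Z>u})=e^{-u^2/2}/\sqrt{2\pi},\qquad\text{where }x=\Pr(Z>u). \]
It is concave, vanishes at $0$ and $1$, and satisfies $I''=-1/I$.

Let $p_1,\dots,p_n>0$ have sum $1$, where $n\ge2$. For $E\subset\{1,\dots,n\}$ write $p(E)=\sum_{i\in E}p_i$, and for a partition $\Pi$ of $\{1,\dots,n\}$ put
\[ \Delta(\Pi)=\sum_iI(p_i)-\sum_{E\in\Pi}I(p(E)). \]
Given distinct $a_1,\dots,a_n\in{\bf P}^1(\K)$ and $t>0$, join $i$ and $j$ when $\lambda_v(a_i,a_j)\ge t$. Let $\Pi_v(t)$ be the partition into connected components.

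\head{Proposition.}{\sl For every $\epsilon>0$ there is a $C$, independent of the points $a_i$, such that}
\begin{equation}
\sum_{v\in S}n_v\int_0^\infty\Delta(\Pi_v(t))\,dt\le\sum_i(2I(p_i)+\epsilon)\,h(a_i)+C.
\end{equation}

The proof combines Dyson's lemma with an interpolation determinant. For arguments of this kind in which one point approximates targets of smaller height, see Bombieri [B], Corvaja [C] and Maculan [M]. The idea of bounding contacts within one family by an auxiliary polynomial has a geometric precedent in [ESZ].

\pf{Proof.}{\sl Step 1: passage to a limit.} Suppose that (4.1) fails along a sequence of configurations with $C\to\infty$. By (2.2), $H=\lceil\sum h(a_i)\rceil\to\infty$, and on a subsequence
\[ h(a_i)/H\to\theta_i,\qquad\lambda_v(a_i,a_j)/H\to u_{v,ij}\ge0\quad(v\in S). \]
Here $\sum\theta_i=1$. For $t>0$, the relation ``$i=j$ or $u_{v,ij}\ge t$'' is an equivalence relation. Let $\Pi'_v(t)$ be its partition. By dominated convergence, we reach a contradiction if we prove that
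\begin{equation}
\sum_{v\in S}n_v\int_0^\infty\Delta(\Pi'_v(t))\,dt\le2\sum_i\theta_iI(p_i).
\end{equation}

Let $Z_k$ be the sum of $k$ independent variables uniform on $[0,1]$. For $x=\Vol(t)$ put
\[ w(x)={\bf E}(Z_k1_{Z_k\le t}),\qquad I_k(x)=kx/2-w(x). \]
By the central limit theorem and uniform integrability, $I_k(x)\sqrt{12/k}\to I(x)$. So it suffices to prove (4.2) for each fixed $k$ with $I_k$ in place of $I$. We then write $\Delta_k$ for $\Delta$.

Let $\eta>0$ be small. Choose $k$ members $(a_i^{(l)})$ of the sequence for which the above ratios are within $\eta$ of their limits. We also require that $H_1\ge k/\eta$, and that the $H_{l+1}/H_l$ be large. Let $R$ be a large multiple of $H_1\cdots H_k$, and put $d_l=R/H_l$ and $N=\prod(d_l+1)$. Then $\sum d_l\le\eta R$, and we may suppose that the product in Theorem A is at most $1+\eta$. Implied constants below do not depend on $\eta$, on the chosen members or on $R$. Factors such as $2^{\sum d_l}$ and $N$ are $e^{O(\eta R)}$.

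{\sl Step 2: the determinant.} To a point $(\alpha:1)$ attach the frame $\x=(\alpha,1)$, $\y=(1,0)$. To $(1:0)$ attach $\x=(1,0)$, $\y=(0,1)$. For a polynomial $\Phi$ on $({\bf P}^1)^k$ of degrees $d_l$, and for $0\le\sigma_l\le d_l$, let $J^i_\sigma(\Phi)$ be the coefficient of $\prod T_l^{\sigma_l}$ in
\[ \Phi\big(\x_i^{(1)}+T_1\y_i^{(1)},\dots,\x_i^{(k)}+T_k\y_i^{(k)}\big). \]
Define $t_i$ by $\Vol(t_i)=(1+2\eta)p_i$, and let $\Sigma_i=\{\sigma:\iota(\sigma)<t_i\}$. For large $R$,
\begin{equation}
|\Sigma_i|=N(p_i+O(\eta)),\qquad\sum_{\sigma\in\Sigma_i}\iota(\sigma)=N(w(p_i)+O(\eta)).
\end{equation}
Form the matrix whose rows are the values of the $J^i_\sigma$, $\sigma\in\Sigma_i$, on the $N$ monomials. By Theorem A it has rank $N$. Adjoining $O(\eta N)$ standard unit columns, we obtain a non-singular square matrix ${\mathcal M}$ over $\K$.

At a place $v$, replace each frame having $|\alpha|_v>1$ by $\x'=(1,1/\alpha)$, $\y'=(0,1)$. All frames then have determinant $\pm1$ and entries of absolute value at most $1$. In one variable of degree $d$, the new functionals are
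\[ J'_\sigma=\sum_{\tau\le\sigma}(-1)^\tau\binom{d-\tau}{\sigma-\tau}\alpha^{\sigma+\tau-d}J_\tau. \]
Each $\Sigma_i$ is closed under decreasing the $\sigma_l$. So the change of frames is a triangular transformation of the rows. Apply it to ${\mathcal M}$ and call the result ${\mathcal M}_v$. The product formula for $\det{\mathcal M}$ and (4.3) give
\begin{equation}
\begin{split}
\sum_vn_v\log|\det{\mathcal M}_v|_v&=\sum_i\sum_{\sigma\in\Sigma_i}\sum_l(2\sigma_l-d_l)h(a_i^{(l)})\\
&=-2RN\sum_i\theta_iI_k(p_i)+O(\eta RN).
\end{split}
\end{equation}

Expand $\det{\mathcal M}_v$ along the adjoined columns. Apart from binomial coefficients, their entries are at most $A_v=\prod_{i,l}|\x_i^{(l)}|_v^{d_l}$, and $\sum n_v\log A_v\le kR$. These columns therefore contribute $O(\eta RN)$ in total. It remains to bound the $N\times N$ minors of the first $N$ columns. For $v\notin S$ they have absolute value at most $1$. We claim that for $v\in S$ they have absolute value at most
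\begin{equation}
\exp\Big(-RN\int_0^\infty\Delta_k(\Pi'_v(t))\,dt+O(\eta RN)\Big).
\end{equation}
Comparing this with (4.4) and letting $\eta\to0$ will prove (4.2).

{\sl Step 3: proof of (4.5).} Fix $v\in S$, and use the frames and functionals at $v$. Consider a minor with $N_i$ rows from $\Sigma_i$. Only $O(\eta N)$ rows are omitted, so these rows still satisfy (4.3).

Let $0=\tau_0<\dots<\tau_b$ be the distinct numbers among $0$ and the $u_{v,ij}$. Put $\Pi_c=\Pi'_v(\tau_c)$ for $1\le c\le b$, and let $\Pi_{b+1}$ be the partition into singletons. In a valued extension of $\K_v$, choose $\rho_{c,l}$ of absolute value $e^{-\tau_cH_l}$. Then $\rho_c^\sigma=\prod_l\rho_{c,l}^{\sigma_l}$ has absolute value $e^{-\tau_cR\,\iota(\sigma)}$.

Choose a representative $i(E)$ of each class $E$. Let $F(c,c')$ be the largest absolute value of a determinant formed by taking, for each $E\in\Pi_c$, exactly $\sum_{i\in E}N_i$ of the $N$ rows $\rho_{c'}^\sigma J_\sigma^{i(E)}$. Clearly $F(1,0)\le e^{O(\eta RN)}$.

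In a non-zero determinant, the multi-indices used for a class $E$ are distinct. So the sum of their values $\iota(\sigma)$ is at least $N(w(p(E))-O(\eta))$. Hence, for $1\le c\le b$,
\[ F(c,c)\le F(c,c-1)\exp\Big(-RN(\tau_c-\tau_{c-1})\sum_{E\in\Pi_c}w(p(E))+O(\eta RN)\Big). \]

If $i,j$ lie in one class of $\Pi_c$, then $|\det(\x_i^{(l)},\x_j^{(l)})|_v\le|\rho_{c,l}|_v\,e^{\eta H_l}$. So the matrix expressing $(\x_i^{(l)},\rho_{c,l}\y_i^{(l)})$ in terms of $(\x_j^{(l)},\rho_{c,l}\y_j^{(l)})$ has entries at most $2e^{\eta H_l}$. Each row $\rho_c^\sigma J^i_\sigma$ is therefore a linear combination of the rows $\rho_c^{\sigma'}J^j_{\sigma'}$, with coefficients whose absolute values have sum at most $e^{O(\eta R)}$. Since $\Pi_{c+1}$ refines $\Pi_c$, multilinearity gives
\[ F(c+1,c)\le e^{O(\eta RN)}F(c,c). \]

Finally, by (4.3), our minor is at most
\[ F(b+1,b)\exp\Big(RN\tau_b\sum_iw(p_i)+O(\eta RN)\Big). \]
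Combining these estimates, and using $\sum_{E\in\Pi}w(p(E))-\sum_iw(p_i)=\Delta_k(\Pi)$, we obtain (4.5). \hfill Q.E.D.

\pf{Proof of Theorem 2.}Give the points of $A$ weight $\alpha=1/(2r)$, and those of $B$ weight $\beta=1/(2s)$. Put $\psi(x)=I(x)/x$ and $g=\psi(\alpha)-I'(\beta)>0$. By concavity, every class contributes a non-negative amount to $\Delta$. A class with $i$ points of $A$ and $j\ge1$ points of $B$ contributes
\[ iI(\alpha)+jI(\beta)-I(i\alpha+j\beta)\ge iI(\alpha)-i\alpha I'(j\beta)\ge i\alpha g. \]
A point $a\in A$ lies in such a class whenever $t\le\max_{b\in B}\lambda_v(a,b)$. So for every $\epsilon'>0$ the Proposition gives
\begin{equation}
g\,\Lambda_S(A,B)\le(2\psi(\alpha)+\epsilon')h(A)+(2\psi(\beta)+\epsilon')h(B)+O(1).
\end{equation}
If $s$ is fixed and $r\to\infty$, then $\psi(\alpha)\to\infty$ and $g/\psi(\alpha)\to1$. This proves (ii).

For (i), note that $y=\psi(x)$ is the mean of $Z$ given $Z>u$. Jensen's inequality gives $e^{y^2}<{\bf E}(e^{yZ})/x=e^{y^2/2}/x$. Thus $\psi(x)<\sqrt{2\log(1/x)}$. From $I''=-1/I$ and another application of Jensen's inequality,
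\[ g=\frac1\alpha\int_0^\alpha\frac{dx}{\psi(x)}+\int_\alpha^\beta\frac{dx}{x\psi(x)}\ge\frac{1+\log(r/s)}{\sqrt{2\log(2er)}}. \]
Hence $2\psi(\alpha)/g$ and $2\psi(\beta)/g$ are less than $4\,\omega(r,s)$, and (i) follows from (4.6). \hfill Q.E.D.

\section{Consequences of Theorems 1 and 2}

Let $\G$ be a finite extension of $\K$, which we may take to be Galois. Let $T$ be the set of places of $\G$ above $S$. We apply Theorems 1 and 2 to $\G$ and $T$.

Suppose that $F=L_1\cdots L_q$ over $\G$, where $q>m$ and any $m+1$ of the factors are independent. We measure how well the factors are separated by
\[ \theta_w=\max_J\log\frac{\prod_{j\in J}|L_j|_w}{|\det(L_j)_{j\in J}|_w},\qquad
\Theta(F)=\exp\Big(-[\K:{\bf Q}]\sum_{w\in T}n_w\theta_w\Big). \]

\head{Theorem 3.}{\sl Let $0<\epsilon\le1$. There is a $C=C(\K,S,\G,m,q,\epsilon)>0$ such that, for every $F\in O_S[X_0,\dots,X_m]$ as above,
\[ N_S(F(\x))\ge C\,\Theta(F)^{q-m}H_S(F)^{1-\epsilon}H_S(\x)^{q-m-1-\epsilon} \]
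for all $\x\in O_S^{m+1}$ outside at most $(2q)^{c(m,\epsilon)}$ proper subspaces.}

\pf{Proof of Theorem 3.}Put $\lambda_{w,j}=\log(|L_j|_w|\x|_w/|L_j(\x)|_w)$, and let $J$ index the $m+1$ largest of these numbers. By Cramer's rule, the least of those indexed by $J$ is at most $\theta_w+O(1)$. Hence
\[ \sum_j\lambda_{w,j}\le\lambda_w(\bL,\x)+(q-m)\theta_w+O(1). \]
With $d=[\K:{\bf Q}]$, the lemmas of Gauss and Gelfond give
\[ \log N_S(F(\x))=\log H_S(F)+q\log H_S(\x)-d\sum_{w\in T}n_w\sum_j\lambda_{w,j}+O(1). \]
Now apply Theorem 1, together with $d\,h(\x)\le\log H_S(\x)$ and $d\,h(\bL)\le\log H_S(F)+O(1)$. \hfill Q.E.D.

\bigskip
In the rest of this section, $P,Q\in O_S[X,Y]$ are binary forms of degrees $r\ge s\ge3$ such that $PQ$ is a product of pairwise non-proportional linear forms over $\G$. The constants $C>0$ and the implied constants depend only on $\K,S,\G,r,s$ and $\epsilon$.

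\head{Theorem 4.}{\sl There is an absolute constant $c$ such that
\[ N_S(\Res(P,Q))\ge C\big(N_S(D(P))^{s/(r-1)}N_S(D(Q))^{r/(s-1)}\big)^{\frac12-c\,\omega(r,s)/s}. \]
For every $r\ge s\ge3$, this is false with $c=1/48$ for $O_S={\bf Z}$ and a suitable $\G$.}

\head{Theorem 5.}{\sl For every $\epsilon>0$ there is an $n_0$, depending only on $\epsilon$, with the following properties.

{\rm(i)} If $r\ge n_0$, then for some $U\in GL_2(O_S)$,
\[ H_S(P_U)\le C\,N_S(D(P))^{(2+\epsilon)/(r-1)}. \]

{\rm(ii)} If $r\ge s\ge n_0$, then for some $U\in GL_2(O_S)$,
\[ N_S(\Res(P,Q))\ge C\big(H_S(P_U)^sH_S(Q_U)^r\big)^{1/4-\epsilon}. \]
For $O_S={\bf Z}$ and $\G={\bf Q}(i)$, neither $2$ nor $1/4$ can be improved.}

\bigskip
The last assertions of these two theorems are proved in Section 6.

Let $A,B\subset{\bf P}^1(\G)$ be the sets of zeros of $P,Q$. Put
\[ \nu(a,b)=\sum_{w\notin T}n_w\lambda_w(a,b)\ge0. \]
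This is invariant under $GL_2(O_S)$. Let $\nu_{AA},\nu_{BB},\nu_{AB}$ be its means over pairs of distinct points from the indicated sets. Put $\chi_P=-r^{-1}\sum_{v\notin S}n_v\log|P|_v\ge0$, and define $\chi_Q$ likewise. With $d=[\K:{\bf Q}]$, factorization and Gauss's lemma give
\begin{equation}
\begin{split}
\log N_S(\Res(P,Q))&=drs\,(\nu_{AB}+\chi_P+\chi_Q),\\
\log N_S(D(P))&=dr(r-1)\,(\nu_{AA}+2\chi_P),\\
\log H_S(P)&=dr\,(h(A)+\chi_P)+O(1).
\end{split}
\end{equation}

\head{Lemma 3.}{\sl Let ${\mathcal Z}$ be either $A$, with weights $p_a=1/r$, or $A\cup B$, with weights $1/(2r)$ on $A$ and $1/(2s)$ on $B$. Put $\delta=\sum_{a\ne b}p_ap_b\,\nu(a,b)$. If the largest weight $p$ is small enough in terms of $\epsilon$ alone, then for some $U\in GL_2(O_S)$,}
\[ \sum_{a\in{\mathcal Z}}p_ah(Ua)\le(2+\epsilon)\delta+O(1). \]

\pf{Proof.}By Northcott's theorem the left side attains a minimum $\bar h$. We may assume that it does so at $U=1$. For $w\in T$, $a\in{\mathcal Z}$ and $t>0$, let $z=z_{w,a}(t)$ be the weight of $\{b\ne a:\lambda_w(a,b)\ge t\}$. For a function $f$ with $f(0)=0$, write
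\[ \langle f(z)\rangle=\sum_{w\in T}n_w\sum_ap_a\int_0^\infty f(z_{w,a}(t))\,dt. \]
Let $\eta>0$. We shall show that, if $p$ is small in terms of $\eta$, then
\begin{align}
\langle z\rangle&\ge(2-2p)\bar h-\delta-O(1),\\
(1-\eta)^2\langle\min(2z,1)\rangle&\le(2+2\eta)\bar h+O(1),\\
\langle(2z-1)^+\rangle&\le(1+2p)\bar h+O(1).
\end{align}
Since $2z=\min(2z,1)+(2z-1)^+$, these imply the lemma when $\eta$ is small. Inequality (5.2) is immediate from (2.2).

To prove (5.3), fix $j$ with $2^{-j}\le\eta$. Draw $b_1,\dots,b_j\in{\mathcal Z}$ independently according to the weights, and let $B'$ be the set of points drawn. Apply Theorem 2 (ii), with $\eta/j$ for $\epsilon$, to $(A\setminus B',B')$. If ${\mathcal Z}=A\cup B$, apply it also to $(B\setminus B',B')$. For small $p$ this gives
\[ \sum_{a\notin B'}p_a\sum_{w\in T}n_w\max_{b\in B'}\lambda_w(a,b)\le(2+\eta)\bar h+\frac\eta j\sum_ih(b_i)+O(1). \]
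The probability that $a\notin B'$ and that $\lambda_w(a,b_i)\ge t$ for some $i$ is
\[ (1-p_a)^j-(1-p_a-z)^j\ge(1-p)^j(1-(1-z)^j)\ge(1-\eta)^2\min(2z,1). \]
Taking expectations gives (5.3).

To prove (5.4), let $v\in S$ and $w\mid v$. Let $\tau_v$ be the largest $t$ for which $z_{w,a_0}(t)>1/2$ for some $a_0$. If there is no such $t$, put $\tau_v=0$ and let $\xi_v$ below be arbitrary.

Any two subsets of weight greater than $1/2$ meet. Hence $\lambda_w(a_0,a_0')\ge\tau_v-O(1)$ for all conjugates $a_0'$ of $a_0$ over $\K_v$. Average these conjugates in a standard affine coordinate in which they have absolute value at most $1$. We obtain $\xi_v\in{\bf P}^1(\K_v)$ with $\lambda_w(a_0,\xi_v)\ge\tau_v-O(1)$.

Let $y(t)$ be the weight of $\{b:\lambda_w(b,\xi_v)\ge t-C_0\}$, where $C_0=O(1)$ is large. Then $y(t)>1/2$ for $0<t\le\tau_v$. By the same intersection argument, $z_{w,a}(t)\le y(t)$ whenever $z_{w,a}(t)>1/2$. So for every $a$,
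\[ \int_0^\infty(2z_{w,a}(t)-1)^+dt\le\int_0^{\tau_v}(2y(t)-1)\,dt=2\sum_bp_b\min(\lambda_w(b,\xi_v),\tau_v)-\tau_v+O(1). \]
By Galois invariance, the same $\xi_v,\tau_v$ serve for all $w\mid v$. Put $\tau=\sum_{v\in S}n_v\tau_v$ and
\[ e(b)=h(b)-\sum_{v\in S}\sum_{w\mid v}n_w\min(\lambda_w(b,\xi_v),\tau_v)+\frac\tau2,\qquad\bar e=\sum_bp_be(b). \]
We have shown that $\langle(2z-1)^+\rangle\le2\bar h-2\bar e+O(1)$. It remains to prove that $\bar e\ge(\frac12-p)\bar h-O(1)$.

Represent $\xi_v$ by a vector whose largest coordinate is $1$. Complete it to a basis of determinant $\pm1$ by a standard unit vector $\y_v$. Apply Theorem C (i) to the coefficient vectors of binary linear forms $f$, with the conditions $|f(\xi_v)|_v\le e^{-\tau_v}$ and $|f(\y_v)|_v\le1$. We obtain independent forms $f_0\in{\mathcal C}(\mu_0)$ and $f_1\in{\mathcal C}(\mu_1)$, with $\mu_0+\mu_1=\tau+O(1)$. Put $u=\mu_1-\tau/2$. Writing $b$ in the bases $\xi_v,\y_v$, we find
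\begin{equation}
0\le h(f_0(b):f_1(b))\le e(b)+u+O(1).
\end{equation}
If $f_0(b)\ne0$, the product formula for $f_0(b)$ gives in the same way $e(b)\ge u-O(1)$.

The matrix of $f_0,f_1$ has entries in $O_S$, and its determinant has bounded $S$-norm. Its image is thus one of finitely many submodules of $O_S^2$. So it equals $V_0U$, where $V_0$ lies in a fixed finite set and $U\in GL_2(O_S)$. Minimality and (5.5) now give $\bar h\le\bar e+u+O(1)$. This suffices if $u\le0$. If $u>0$, then $\bar e\ge(1-2p)u-O(1)$, because $f_0$ vanishes at no more than one point of ${\mathcal Z}$. Hence $(1-2p)\bar h\le(2-2p)\bar e+O(1)$, which again suffices. \hfill Q.E.D.

\bigskip
The next lemma is a form of the familiar positivity of logarithmic energy. Put $\nu_0=(\nu_{AA}+\nu_{BB})/2$.

\head{Lemma 4.}{\sl We have $\nu_0-\nu_{AB}\le(3/s)\Lambda_T(A,B)+O(1)$.}

\pf{Proof.}Up to $O(1)$, the number $\lambda_w(a,b)$ is the measure of the set of $t>0$ for which $a,b$ lie in one class of the partition $\Pi_w(t)$ of $A\cup B$. By (2.2), the heights cancel in $\nu_0-\nu_{AB}$, and
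\[ \nu_0-\nu_{AB}=\sum_{w\in T}n_w\int_0^\infty\sum_{E\in\Pi_w(t)}\Big(\frac{ij}{rs}-\frac{i(i-1)}{2r(r-1)}-\frac{j(j-1)}{2s(s-1)}\Big)dt+O(1), \]
where $i=|E\cap A|$ and $j=|E\cap B|$. A summand can be positive only if $i,j\ge1$ and $j-1<2si/r\le2i$. In that case, by the inequality of the means, it is at most
\[ \frac{ij-(i-1)(j-1)}{rs}=\frac{i+j-1}{rs}\le\frac{3i}{rs}. \]
The class of $a\in A$ meets $B$ only for $t\le\max_{b\in B}\lambda_w(a,b)+O(1)$. The lemma follows. \hfill Q.E.D.

\pf{Proof of the inequalities in Theorems 4 and 5.}For ${\mathcal Z}=A$ we have $\delta\le\nu_{AA}$. So Theorem 5 (i) follows from Lemma 3 and (5.1).

For ${\mathcal Z}=A\cup B$ we have $\delta\le(\nu_0+\nu_{AB})/2$. Let $0<\epsilon\le1$, and let $s$ be large in terms of $\epsilon$. After a transformation in $GL_2(O_S)$, Lemma 3 gives
\begin{equation}
h(A)+h(B)\le(2+\epsilon)(\nu_0+\nu_{AB})+O(1).
\end{equation}
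Write $\omega=\omega(r,s)$. Lemma 4, Theorem 2 (i) and (5.6) give $\nu_0-\nu_{AB}\le(36\omega/s)(\nu_0+\nu_{AB})+O(1)$. Therefore
\begin{equation}
\nu_{AB}\ge(1-72\,\omega/s)\,\nu_0-O(1).
\end{equation}
Taking $\epsilon=1$ and using (5.1), we obtain Theorem 4 with $c=36$ for all $s$ above an absolute bound. For the remaining $s$, enlarge $c$ until the exponent is negative; the inequality is then trivial.

Finally, $\omega/s\to0$ as $s\to\infty$, uniformly in $r$. So for large $s$, (5.6) and (5.7) give $h(A)+h(B)\le(4+3\epsilon)\nu_{AB}+O(1)$. By (5.1), this proves Theorem 5 (ii). \hfill Q.E.D.

\section{Some examples}

We first show that Theorem 5 is sharp. For even $r,s$ and a large integer $N$, put
\[ P=\prod_{j=1}^{r/2}\big((X-jY)^2+N^2Y^2\big),\qquad Q=\prod_{j=1}^{s/2}\big((X+jY)^2+N^2Y^2\big). \]
These forms split over ${\bf Q}(i)$, and $|D(P)|\asymp N^{r^2/2}$, $|\Res(P,Q)|\asymp N^{rs/2}$. Every $U\in GL_2({\bf Z})$ has a column $(x,y)$ with $y\ne0$. Then $P(x,y)\ge N^r$ and $Q(x,y)\ge N^s$ are coefficients of $P_U$ and $Q_U$. So for all $U$,
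\[ H(P_U)\gg|D(P)|^{2/r},\qquad|\Res(P,Q)|\ll\big(H(P_U)^sH(Q_U)^r\big)^{1/4}. \]
This proves the last assertion of Theorem 5.

\bigskip
Next let $r\ge s$ be arbitrary. Put $\rho=\lfloor r/s\rfloor+1$, let $k\ge1$ be the largest integer with $\rho^{k-1}\le s$, and put $f=\lfloor s/\rho^{k-1}\rfloor$. Since $2s\le\rho^{k+1}$ and $\rho\le er/s$, we have
\begin{equation}
\omega(r,s)\le k+2\le3k.
\end{equation}
Consider the integer vectors $(x_1,\dots,x_k,y)$ with $0\le x_j<\rho$ and $1\le y\le f$. Put those with $\rho\mid x_1+\dots+x_k$ into a set $B_0$, and the others into a set $A_0$. These sets have $s'=f\rho^{k-1}$ and $r'=(\rho-1)s'$ elements, where $s/2<s'\le s$ and $r/4<r'\le r$. Complete them to sizes $s$ and $r$ by vectors $(0,\dots,0,y)$ with distinct $y>f$.

Fix a totally real field of degree $k$ and a small $\epsilon>0$. By Dirichlet's unit theorem, there are a unit and a number $w>0$ such that the conjugates $\eta_j$ of the unit satisfy
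\[ (1-\epsilon)w<\log|\eta_2|<\dots<\log|\eta_k|<w. \]
For $k=1$, take $\eta_1=w=1$. For large $N$, let $A,B$ be the images of $A_0,B_0$ under
\[ (x_1,\dots,x_k,y)\mapsto x_1\eta_1^N+\dots+x_k\eta_k^N+y\lceil e^{Nw}\rceil. \]
Both $A_0$ and $B_0$ are invariant under permutations of the $x_j$. Hence $P=\prod_{a\in A}(X-aY)$ and $Q=\prod_{b\in B}(X-bY)$ have integer coefficients. They split over a Galois field $\G$ independent of $N$.

In the difference of the images of two distinct vectors, the last non-zero term dominates. Up to $O(k\epsilon)+o(1)$, the logarithm of the absolute difference, divided by $Nw$, is therefore $1-k$ if the vectors differ only in $x_1$, and $1$ otherwise.

Among the pairs in $A_0\times B_0$, those that differ only in $x_1$ form a proportion $\theta=r'/(rs)$, and $1/(4s)<\theta\le1/s\le1/k$. Among the pairs of distinct vectors of $A_0$, the proportion is $r'(\rho-2)/(r(r-1))\le\theta$. In $B_0$ there are no such pairs. So for $s\ge3$, with the same error terms,
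\[ \frac{\log|\Res(P,Q)|}{rsNw}=1-k\theta,\qquad
\frac{\log\big(|D(P)|^{s/(r-1)}|D(Q)|^{r/(s-1)}\big)}{rsNw}\ge2-k\theta. \]
Let $N\to\infty$ and then $\epsilon\to0$. By (6.1), every exponent $\kappa$ for which (1.2) holds over $\G$ satisfies
\[ \kappa\le\frac{1-k\theta}{2-k\theta}\le\frac12-\frac{k\theta}4<\frac12-\frac{\omega(r,s)}{48s}. \]
This completes the proof of Theorem 4.

The same sets justify Remark 3. Let $T$ be the set of infinite places of $\G$. All points of $A\cup B$ have height at most $Nw+O(1)$. At each place in $T$, there are $r'>r/4$ points of $A$ within distance $O(|\eta_1|^N)$ of a point of $B$. Hence
\[ \Lambda_T(A,B)\ge\tfrac18(1-\epsilon)(k-1)\,(h(A)+h(B))-O(1), \]
while $k-1\ge\omega(r,s)-3$ by (6.1).

\section{References}

\noindent[B] E. Bombieri, {\sl On the Thue--Siegel--Dyson theorem}, Acta Math., 148(1982), 255--296.

\medskip\noindent[BG] E. Bombieri and W. Gubler, {\sl Heights in Diophantine Geometry}, Cambridge University Press, 2006.

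\medskip\noindent[BV] E. Bombieri and J. Vaaler, {\sl On Siegel's lemma}, Invent. Math., 73(1983), 11--32.

\medskip\noindent[C] P. Corvaja, {\sl Autour du th\'eor\`eme de Roth}, Monatsh. Math., 124(1997), 147--175.

\medskip\noindent[ESZ] J. Ellenberg, J. Solymosi and J. Zahl, {\sl New bounds on curve tangencies and orthogonalities}, Discrete Analysis, 2016, Paper 18.

\medskip\noindent[EV] H. Esnault and E. Viehweg, {\sl Dyson's lemma for polynomials in several variables (and the theorem of Roth)}, Invent. Math., 78(1984), 445--490.

\medskip\noindent[E 1] J.-H. Evertse, {\sl Estimates for reduced binary forms}, J. Reine Angew. Math., 434(1993), 159--190.

\medskip\noindent[E 2] J.-H. Evertse, {\sl An improvement of the quantitative subspace theorem}, Compositio Math., 101(1996), 225--311.

\medskip\noindent[E 3] J.-H. Evertse, {\sl Lower bounds for resultants II}, in ``Number Theory'' (Eger, 1996), de Gruyter, 1998, 181--198.

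\medskip\noindent[EF] J.-H. Evertse and R. G. Ferretti, {\sl A further improvement of the quantitative subspace theorem}, Ann. of Math., 177(2013), 513--590.

\medskip\noindent[EGy] J.-H. Evertse and K. Gy\H ory, {\sl Lower bounds for resultants I}, Compositio Math., 88(1993), 1--23.

\medskip\noindent[GyR] K. Gy\H ory and Min Ru, {\sl Integer solutions of a sequence of decomposable form inequalities}, Acta Arith., 86(1998), 227--237.

\medskip\noindent[M] M. Maculan, {\sl Geometric invariant theory and Roth's theorem}, arXiv:1305.0926.

\medskip\noindent[RV] Min Ru and P. Vojta, {\sl Schmidt's subspace theorem with moving targets}, Invent. Math., 127(1997), 51--65.

\medskip\noindent[Sch 1] W. M. Schmidt, {\sl Diophantine Approximation}, Lecture Notes in Math. 785, Springer, 1980.

\medskip\noindent[Sch 2] W. M. Schmidt, {\sl Vojta's refinement of the subspace theorem}, Trans. Amer. Math. Soc., 340(1993), 705--731.

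\medskip\noindent[V 1] P. Vojta, {\sl A refinement of Schmidt's subspace theorem}, Amer. J. Math., 111(1989), 489--518.

\medskip\noindent[V 2] P. Vojta, {\sl Roth's theorem with moving targets}, Amer. J. Math., 118(1996), 989--996.

\medskip\noindent[X] {\sl A classical proof of Vojta's conjecture for blowups of abelian surfaces and Silverman's GCD conjecture for elliptic divisibility sequences}, preprint, 2026, arXiv:2612.27652.

\end{document}
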